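\documentclass[10pt,oneside,a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate,geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Quasi-invariant measures for water waves]{Quasi-invariant measures for periodic water waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

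\begin{abstract}
The transport of Gaussian measures has been much studied for long wave models such as the BBM equation. In this paper we pass from the models to the full water wave system with surface tension. We prove that the usual Gaussian measures on Sobolev spaces of high regularity are sent to singular measures, but that they become quasi-invariant after a smooth non-anticipative change of unknown. We also identify the density. No smallness of the data is required. The construction applies to a class of quasilinear Hamiltonian equations on the circle, with a dispersion relation of any order greater than one.
\end{abstract}

\maketitle

\section{Introduction}

We consider the water wave system with surface tension in infinite depth
\begin{equation}\label{WW}
\begin{cases}
\partial_t\eta=G(\eta)\psi,\\[1mm]
\partial_t\psi=-\mathsf g\,\eta+\partial_x\Big(\dfrac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)-\dfrac{\psi_x^2}{2}+\dfrac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},
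\end{cases}
\end{equation}
with $x\in\T:=\R/2\pi\Z$ and $\mathsf g\in\R$. Here $G(\eta)\psi:=(\phi_y-\eta_x\phi_x)|_{y=\eta}$, where $\phi$ is the bounded harmonic function in $\{y<\eta(x)\}$ with trace $\psi$. Both unknowns are real with zero average, and the second equation is understood modulo constants. To put them at the same regularity we use
\begin{equation}\label{Def:u}
u:=\big(|D|^{\frac14}\eta,\ |D|^{-\frac14}\psi\big),\qquad D:=-i\partial_x .
\end{equation}

A function $u:\T\to\R^d$ with zero average is identified with its Fourier coefficients $u_n\in\C^d$, $n\geq1$, and $\|u\|_{H^r}^2:=\sum_{n\geq1}n^{2r}|u_n|^2$. Let $g_n$, $n\geq1$, be independent standard complex Gaussian vectors in $\C^d$, and $g_{-n}:=\overline{g_n}$. As in \cite{GLT}, we call $\gamma_s$ the law of
\begin{equation}\label{Def:gamma}
\sum_{n\neq0}\frac{g_n}{|n|^{s+1/2}}e^{inx}.
\end{equation}
It gives measure one to $H^{s-}:=\bigcap_{r<s}H^r$ and measure zero to $H^s$.

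By a solution we mean one which is continuous in time with values in $H^{r_0}$, where $r_0$ is large and independent of $s$. Solutions are unique and propagate higher regularity (Proposition~\ref{prop:unique}). Their local existence is classical, see \cite{AmM,ABZ}, and will not be used. We denote by $\mc O_t$ the set of data whose solution exists up to time $t$, and by $\Phi_t:\mc O_t\to\mc O_{-t}$ the flow. A measure $\mu$ is quasi-invariant if, for all $t$ and all Borel sets $A\subset\mc O_t$, we have $\mu(\Phi_t(A))=0$ exactly when $\mu(A)=0$.

A map between real Banach spaces is called \emph{regular} if it is $C^\infty$ and it is bounded on bounded sets together with each of its derivatives. A regular diffeomorphism is a regular map with a regular inverse. A map $v\mapsto u$ is called \emph{triangular} if $u_n=M_nv_n+y_n$ for all $n$, where the invertible matrix $M_n$ and the vector $y_n$ depend only on $v_1,\dots,v_{n-1}$. Our main result is the following.

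\begin{theorem}\label{TH:WW}
There are $r_0<s_0$ such that the following holds for the flow of \eqref{WW} and for every $s\geq s_0$.
\begin{enumerate}[(i)]
\item There is a triangular map $\Theta$, which is a regular diffeomorphism of $H^r$ for every $r\geq r_0$, such that $\mu_s:=\Theta_\#\gamma_s$ is quasi-invariant. More precisely, for all $t\in\R$ and all Borel sets $A\subset\mc O_t$,
\begin{equation}\label{eq:density}
\mu_s(\Phi_t(A))=\int_A\exp\Big(\int_0^tF(\Theta^{-1}\Phi_\tau u)\,d\tau\Big)\mu_s(du),
\end{equation}
where $F:H^{s-4}\to\R$, defined in \eqref{Def:F}, is continuous and bounded on bounded sets.
\item For all $t$ outside a countable set, the image of $\gamma_s|_{\mc O_t}$ under $\Phi_t$ is singular with respect to~$\gamma_s$.
\end{enumerate}
\end{theorem}

\begin{remark}
Averaging any measure along a flow produces a quasi-invariant one, so the content of (i) lies in the structure of $\mu_s$. The map $\Theta$ is computed from the equation without solving it. The measure $\mu_s$ is carried by $H^{s-}\setminus H^s$ and charges every ball of $H^r$, $r_0\leq r<s$. Under $\mu_s$ each Fourier mode is a non-degenerate Gaussian conditionally on the previous ones. By \eqref{eq:density}, any almost sure property of the series \eqref{Def:gamma} holds for $\Theta^{-1}\Phi_tu$, for $\mu_s$-almost every $u\in\mc O_t$. By (ii), the change of unknown cannot be omitted.
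\end{remark}

Part (i) is a case of a general statement about equations
\begin{equation}\label{eq:general}
\partial_tu=X(u),\qquad u(t):\T\to\R^d,\quad d\in\{1,2\}.
\end{equation}
We set $J:=\pm i$ if $d=1$ and $J:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ if $d=2$. A \emph{coefficient} is a map $u\mapsto c(u)$ which, for some $\ell$ (its \emph{loss}), is regular from $H^{k+\ell}$ to $C^k(\T;\C^{d\times d})$ for all integers $k\geq0$. A \emph{symbol} is a formal series $\sum_{j\geq0}c_jD^{\nu_j}$, where the $c_j$ are coefficients and the real numbers $\nu_j$ decrease to $-\infty$. Products and adjoints of symbols are defined by the usual rules
\begin{equation}\label{eq:Leibniz}
D^\nu c=\sum_{k\geq0}\binom{\nu}{k}(D^kc)D^{\nu-k},\qquad (cD^\nu)^*=D^\nu c^*.
\end{equation}
We write $w^+:=\sum_{n\geq1}w_ne^{inx}$ and make two assumptions.
\begin{enumerate}
\item[(A1)] There is $\ell$ such that, for all $k\geq0$, $X$ is regular from $H^{k+\ell}$ to $H^k$ and
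$$\|X(u)\|_{H^k}\leq C_k(\|u\|_{H^\ell})\,(1+\|u\|_{H^{k+\ell}}).$$
\item[(A2)] There is a symbol $b=\sum_jb_jD^{m_j}$, with $b^*=b$, with $m:=m_0>1$, and with $b_0$ diagonal and positive, which describes the differential $X'$ in the following sense. For every $L>0$ there is $r$ such that the map sending $w$ to the positive modes of
$$X'(u)w-\sum_{m_j>-L}Jb_j(u)D^{m_j}w^+$$
is bounded from $H^0$ to $H^L$, uniformly for $u$ in bounded subsets of $H^r$.
\end{enumerate}
For a Hamiltonian equation, $b^*=b$ expresses the symmetry of the Hessian of the energy.

\begin{theorem}\label{TH:general}
Assume (A1) and (A2). Then part (i) of Theorem~\ref{TH:WW} holds for \eqref{eq:general}, with $H^{s-2m-1}$ in place of $H^{s-4}$. Moreover $\mu_s(\mc O_t)\to1$ as $t\to0$.
\end{theorem}

\begin{remark}
Taking $u=|D|^{-1/2}\phi$ and $J=-i$, Theorem~\ref{TH:general} applies to
$$\partial_t\phi+\partial_x\big(|D|^\alpha\phi+P(\phi)\big)=0$$
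for every $\alpha>0$ and every smooth $P$, with $b=D^{1+\alpha}+D^{1/2}P'(\phi)D^{1/2}$. It also applies, with $m=3$, to the quasilinear KdV equations with energy $\int P(\phi,\phi_x)\,dx$, where $P$ is smooth and $\partial_2^2P>0$.
\end{remark}

The classical theorems on nonlinear images of Gaussian measures, such as those of Ramer \cite{Ramer} and Cruzeiro \cite{Cru}, concern perturbations with values in the Cameron--Martin space. Tzvetkov \cite{sigma} went beyond this setting for BBM type equations, which are semilinear models for water waves. Genovese, Luc\`a and Tzvetkov lowered the dispersion down to the Benjamin--Ono--BBM equation \cite{GLT0,GLT}, and asked in \cite{GLT} for a robust way to identify the transported density. Forlano \cite{For} then lowered the regularity. Formulas for the density are known for several semilinear models, see for instance \cite{DT,GLT0}. The closest result with a derivative loss in the nonlinearity is that of Planchon, Tzvetkov and Visciglia \cite{PTV} on the generalised KdV equation, based on modified energies. In all these works the leading part of the equation has constant coefficients, and the measure is absolutely continuous with respect to a Gaussian one.

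In the opposite direction, quasi-invariance can fail for dispersionless flows \cite{OST,CT}, for Schr\"odinger equations in high dimension \cite{Coe}, and for linear transport \cite{dSL}, where the proof is pseudo-differential. An exceptional set of times like ours appears in \cite{CT}. For the Benjamin--Ono equation, integrability allows one to build invariant measures as nonlinear images of product measures \cite{TzBO}. Small random gravity waves have been studied by other means in \cite{DIP,BGMS}. We know of no earlier result like Theorem~\ref{TH:WW}(i) for water waves, or for another equation whose leading coefficient depends on the solution.

Let us describe the proof. Short waves ride on a surface shaped by the long ones, so a covariance for the short waves can be preserved only if it depends on the long waves. We therefore look for a symbol $\Gamma(u)$ solving
\begin{equation}\label{eq:cov}
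\dot\Gamma=a\Gamma+\Gamma a^*,\qquad a:=Jb,
\end{equation}
where the dot is the derivative along the flow. This is the equation for the covariance of a random solution of the linearised problem. We solve it to all orders by a formal version of the reduction to constant coefficients developed for water waves in \cite{IPT,AB,BD}. Then we factorise $\Gamma$ as in Szeg\H o's prediction theory. This gives a recursion which generates the modes of $u$ one at a time, and defines $\Theta$. The use of an adapted map to describe a singular measure has an analogue in \cite{BG}. Here it is what makes $\Theta$ invertible for large data. In the new unknown the vector field is skew-symmetric in the Cameron--Martin space up to a very smoothing term, so its Gaussian divergence $F$ is a continuous function. No estimate on Wiener chaos is needed to control the density.

Finally we comment on the assumptions. The condition $m>1$ is essential for our solution of \eqref{eq:cov}, so we say nothing about pure gravity waves or about the equation of \cite{GLT}. We have not computed $s_0$. The results hold for as long as the solution exists, and we make no claim of global existence.

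In Section~\ref{sect:lin} we check (A1) and (A2) for water waves. In Section~\ref{sect:formal} we solve \eqref{eq:cov}. In Section~\ref{sect:smoothing} we construct $\Theta$ and derive the new equation. Theorem~\ref{TH:general} is proved in Section~\ref{sect:quasi}, and Theorem~\ref{TH:WW}(ii) in Section~\ref{sect:sing}.

{\bf Notations.}
$P_N$ is the projection on the modes $n\leq N$, and $\Delta_N:=P_N-P_{N/2}$ for dyadic $N$. We set $\langle v,w\rangle_{H^\sigma}:=\sum_{n\geq1}n^{2\sigma}v_n\cdot\overline{w_n}$, and adjoints of operators refer to $\sigma=0$. The average over $\T$ is $\av$, and $\partial_x^{-1}$ is the primitive with zero average. Differentials are real linear. We fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In (A1) we may and do assume $\ell\geq m$.

\section{The linearised equation}\label{sect:lin}

Here we reduce Theorem~\ref{TH:WW}(i) to Theorem~\ref{TH:general}.

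\begin{proposition}\label{prop:WW}
In the unknown \eqref{Def:u}, the system \eqref{WW} satisfies (A1) and (A2) with
$$d=2,\qquad m_j=\frac{3-j}{2},\qquad b_0=\diag(\lambda^{-3},1),\qquad \lambda:=\sqrt{1+\eta_x^2}.$$
\end{proposition}

We need a classical description of $G(\eta)$. We include the proof to make clear that $\eta$ may be large.

\begin{lemma}\label{lemma:DN}
We have $G(\eta)=|D|+\mc R(\eta)$, where for every integer $k\geq0$ the map $\mc R$ is regular from $H^{k+6}$ to $\mc L(H^{-1},H^k)$, with norm at most $C_k(\|\eta\|_{H^6})(1+\|\eta\|_{H^{k+6}})$.
\end{lemma}

\begin{proof}
We work modulo constants. Let $z(x):=x+i\eta(x)$ and
$$\mc H_\eta w(x):=\frac1{2\pi}\,\mathrm{p.v.}\!\int_\T\cot\Big(\frac{z(x)-z(y)}2\Big)z'(y)w(y)\,dy .$$
Then $\partial_x\mc H_0=|D|$ and $\mc H_\eta=\mc H_0+K_1+iK_2$, where $K_1,K_2$ are real and $K_1+iK_2$ has kernel
$$-\frac1\pi\partial_y\log\Big(\cosh\frac{\eta(x)-\eta(y)}2+i\cot\frac{x-y}2\,\sinh\frac{\eta(x)-\eta(y)}2\Big).$$
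The argument of the logarithm has no singularity on the diagonal and has real part at least one. So the kernel, as an element of $C^k(\T^2)$, is a regular function of $\eta\in C^{k+2}$. By the chain rule and interpolation its norm is at most $C_k(\|\eta\|_{C^2})(1+\|\eta\|_{C^{k+2}})$.

By the Plemelj formulas, $w+i\mc H_\eta w$ and $w-i\mc H_\eta w$ are the traces of bounded periodic holomorphic functions above and below the curve. Suppose that $w$ is real and $(1-K_2)w$ is constant. The first function has constant real part on the curve, so it is constant. Their sum being $2w$, the second has constant imaginary part on the curve, so it is constant too. Hence $w$ is constant. By the Fredholm alternative $1-K_2$ is invertible on $H^{-1}$. The inverse depends smoothly on $\eta\in C^4$, so by compactness it is regular on $H^6$.

Let $\tilde\psi$ be the trace of the harmonic conjugate of $\phi$. The Cauchy--Riemann equations give $G(\eta)\psi=-\partial_x\tilde\psi$, and the Cauchy formula gives $\mc H_\eta(\psi+i\tilde\psi)=i(\psi+i\tilde\psi)$. The real part of the latter reads $(1-K_2)\tilde\psi=-(\mc H_0+K_1)\psi$. Therefore
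$$\mc R(\eta)=\partial_xK_1+\partial_xK_2(1-K_2)^{-1}(\mc H_0+K_1),$$
which has the stated properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:WW}]
(A1) follows from Lemma~\ref{lemma:DN} and the tame estimates for products and compositions. Let $(V,B):=\nabla\phi|_{y=\eta}$, that is
$$B=\lambda^{-2}\big(G(\eta)\psi+\eta_x\psi_x\big),\qquad V=\psi_x-B\eta_x .$$
These are coefficients. The derivative of $G(\eta)\psi$ with respect to $\eta$ in the direction $\zeta$ is
$$-G(\eta)(B\zeta)-\partial_x(V\zeta).$$
This is the shape derivative formula of \cite{Lan}. It holds because the variation of $\phi$ is harmonic with trace $-B\zeta$, while the motion of the boundary adds $V\zeta$ to $\tilde\psi$. Differentiating \eqref{WW} we then find
$$X'(u)=J\mc M\begin{pmatrix}\mathsf g+BV_x+B\circ G\circ B-\partial_x\circ\lambda^{-3}\partial_x&\ V\partial_x-B\circ G\\-\partial_x\circ V-G\circ B&G\end{pmatrix}\mc M,$$
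where $\mc M:=\diag(|D|^{-1/4},|D|^{1/4})$ and $G=G(\eta)$.

We define $Jb$ by replacing $G$ and $|D|$ with $D$, and $\partial_x$ with $iD$, and expanding by \eqref{eq:Leibniz}. The formula shows that $b^*=b$, and that $b_0$ and $m_j$ are as stated. The terms containing $\mc R(\eta)$ are admissible errors in (A2) by Lemma~\ref{lemma:DN}. The other terms are compositions of Fourier multipliers and multiplications by coefficients. In these, the interactions in which a coefficient has frequency at least a fixed fraction of the largest frequency are as smoothing as we wish, if $r$ is large. In the remaining interactions all the frequencies of $w$ are positive and comparable, and \eqref{eq:Leibniz} is Taylor's formula for the multiplier. This gives (A2).
\end{proof}

\section{Formal covariances}\label{sect:formal}

From now on we assume (A1) and (A2). For a coefficient $c$ we set $\dot c(u):=c'(u)[X(u)]$, which is again a coefficient. Acting term by term, the dot is a derivation of the algebra of symbols and commutes with the adjoint. Coefficients are also stable under products, $\partial_x$, $\av$, $\partial_x^{-1}(1-\av)$, exponentials, and
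$$\Pi c:=\tfrac12\hat c(0)+\sum_{k\geq1}\hat c(k)e^{ikx}.$$
The logarithm and the powers of a positive scalar coefficient are coefficients. Indeed, after increasing the loss by one, compactness gives a positive lower bound on bounded sets. We put
\begin{equation}\label{Def:rho}
a:=Jb,\qquad h:=(\det b_0)^{1/d},\qquad\rho:=\frac{h^{-1/m}}{\av(h^{-1/m})}.
\end{equation}
For water waves $\rho=\lambda/\av(\lambda)$ is the normalised density of arc length.

Let $\mathbb S\subset[0,\infty)$ be the additive semigroup generated by $0$, $1$, $m-1$ and the numbers $m-m_j$. It has finitely many points in each bounded interval. The result of this section is the following.

\begin{proposition}\label{prop:formal}
For every $\sigma\in\R$ there is an invertible symbol $f=\sum_{\tau\in\mathbb S}f_\tau D^{-\tau}$ such that:
\begin{enumerate}[(i)]
\item the coefficients of $f$ and $f^{-1}$ have no negative Fourier modes, $f_0$ is diagonal, $\av(f_0)$ is positive, and $f_0f_0^*=\rho^{2\sigma}hb_0^{-1}$;
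\item the symbol $a^\sharp:=f^{-1}(af-\dot f)$ satisfies $a^\sharp=-D^{-2\sigma}(a^\sharp)^*D^{2\sigma}$;
\item each coefficient of $f$ and $f^{-1}$ has a loss independent of $\sigma$, and bounds locally uniform in~$\sigma$.
\end{enumerate}
\end{proposition}

We first solve a Lax equation. It is convenient to enlarge the Lie algebra of symbols by an element $\partial_t$ with $[\partial_t,c]:=\dot c$.

\begin{lemma}\label{lemma:Lax}
There is a symbol $\Lambda$ with exponents in $-2\sigma-\mathbb S$ and leading term $\rho^{2\sigma}h(Jb_0)^{-1}D^{-2\sigma}$, such that $[\partial_t-a,\Lambda]=0$.
\end{lemma}

\begin{proof}
\emph{Reduction to the scalar case.} Let $d=2$. For an invertible symbol $p$ we have
$$p(\partial_t-a)p^{-1}=\partial_t-(pap^{-1}+\dot pp^{-1}).$$
Note that $b_0^{1/2}(Jb_0)b_0^{-1/2}=hJ$. Conjugating by $b_0^{1/2}$, and then by a constant matrix, we turn the leading term of $a$ into $a_0D^m$ with $a_0:=\diag(ih,-ih)$. All exponents remain in $m-\mathbb S$.

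Let $cD^{m-\tau}$, $\tau>0$, be the first term of the off-diagonal part. Conjugation by $1+qD^{-\tau}$ adds $[q,a_0]D^{m-\tau}$ and terms of lower order. Since $h>0$ we can solve $[q,a_0]=-c$. As $\mathbb S$ is discrete, the product of these conjugations converges order by order and makes $a$ diagonal.

Thus, for both values of $d$, it suffices to treat a scalar symbol $a=\pm ihD^m+\cdots$ and to find a symbol $\Lambda_\pm=\rho^{2\sigma}D^{-2\sigma}+\cdots$ commuting with $\partial_t-a$. We then place $(\pm i)^{-1}\Lambda_\pm$ on the diagonal and undo the conjugations.

\emph{The scalar case.} Let $D_\rho:=\rho^{-1}D$. For $\nu\in\N$ we have $D_\rho^\nu=\rho^{-\nu}\sum_{k\geq0}\pi_k(\nu)D^{\nu-k}$, where $\pi_0=1$ and, for $k\geq1$,
$$\pi_k(0)=0,\qquad\pi_k(\nu+1)-\pi_k(\nu)=D\pi_{k-1}(\nu)-\nu(D\log\rho)\,\pi_{k-1}(\nu).$$
So $\pi_k$ is a polynomial in $\nu$, and the same formula defines a symbol $D_\rho^\nu$ for all real $\nu$.

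Since $\av(\rho)=1$, we may set $\beta:=\rho^{-1}\partial_x^{-1}\dot\rho$. Then
$$[\beta\partial_x,D_\rho]=-\rho^{-2}(\rho\beta)_xD=\dot D_\rho .$$
Hence the identities
\begin{equation}\label{eq:Drho}
D_\rho^\nu D_\rho^{\nu'}=D_\rho^{\nu+\nu'},\qquad[\partial_t-\beta\partial_x,D_\rho^\nu]=0
\end{equation}
hold for $\nu,\nu'\in\N$. Up to a power of $\rho$, each of their coefficients is a polynomial in $\nu,\nu'$, so they hold for all real exponents.

We have $h=\kappa\rho^{-m}$ with $\kappa=\kappa(u)>0$ independent of $x$. Because $m>1$, we can write
$$a=\beta\partial_x+\mc N+cD_\rho^{m-\tau}+\text{terms of lower order},\qquad0<\tau\in\mathbb S.$$
Here $\mc N=\pm i\kappa D_\rho^m+\cdots$ is a finite sum of powers of $D_\rho$ with coefficients independent of $x$. Let $Q:=qD_\rho^{1-\tau}$. Scalar symbols commute at leading order, so $\ad Q$ lowers the order by at least $\tau$. Therefore $e^{\ad Q}$ is a well defined automorphism of our Lie algebra. It sends $\partial_t-a$ to $\partial_t-\tilde a$, where
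$$\tilde a=a+[Q,a]+\dot Q+\dots=a\mp m\kappa\rho^{-1}q_x\,D_\rho^{m-\tau}+\text{terms of lower order}.$$
We used $m>1$ again, to count $\dot Q$ among the terms of lower order. The choice
$$q:=\pm(m\kappa)^{-1}\partial_x^{-1}\big(\rho c-\rho\av(\rho c)\big)$$
replaces $c$ by $\av(\rho c)$, and this term joins $\mc N$.

We repeat the step with increasing values of $\tau\in\mathbb S$. The compositions converge order by order to an automorphism which preserves leading terms of symbols. It sends $\partial_t-a$ to $\partial_t-\beta\partial_x-\mc N_\infty$, where $\mc N_\infty$ is a series in $D_\rho$ with coefficients independent of $x$. By \eqref{eq:Drho} this element commutes with $D_\rho^{-2\sigma}$. We take for $\Lambda_\pm$ the preimage of $D_\rho^{-2\sigma}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
From $b^*=b$ and $J^*=-J$ we get $aJ=-Ja^*$. Since $\dot\Lambda=a\Lambda-\Lambda a$, the symbol $\Lambda J$ solves \eqref{eq:cov}. So does its adjoint, and so does
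$$\Gamma:=\tfrac12\big(\Lambda J+(\Lambda J)^*\big)=\Gamma_0D^{-2\sigma}+\cdots,\qquad\Gamma_0=\rho^{2\sigma}hb_0^{-1}.$$

We now solve $fD^{-2\sigma}f^*=\Gamma$. For a Hermitian coefficient $c$ we have $\Pi c+(\Pi c)^*=c$. As $\Gamma_0$ is diagonal and positive, $f_0:=\exp(\Pi\log\Gamma_0)$ satisfies $f_0f_0^*=\Gamma_0$. Moreover $f_0^{\pm1}$ have no negative modes and $\av(f_0)=\exp(\frac12\av\log\Gamma_0)$.

Suppose that the error left by a partial sum of $f$ has leading term $cD^{-2\sigma-\tau}$. The error is self-adjoint, so $c$ is Hermitian. We remove it by adding $f_\tau D^{-\tau}$ with
$$f_\tau:=f_0\,\Pi\big(f_0^{-1}c\,(f_0^*)^{-1}\big),$$
since $f_\tau f_0^*+f_0f_\tau^*=c$. This defines $f$. Its inverse is given by a geometric series, and (i) follows.

Differentiating the factorisation we get
$$f\big(a^\sharp D^{-2\sigma}+D^{-2\sigma}(a^\sharp)^*\big)f^*=a\Gamma+\Gamma a^*-\dot\Gamma=0,$$
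which is (ii). Finally, the conjugations in Lemma~\ref{lemma:Lax} do not depend on $\sigma$. Each coefficient of $f^{\pm1}$ comes from a fixed finite list of operations, in which $\sigma$ enters only through polynomial factors and through $\rho^{2\sigma}$. This gives (iii).
\end{proof}

\section{Smoothing estimates}\label{sect:smoothing}

We now turn the formal conjugation into an exact nonlinear change of unknown.

\begin{proposition}\label{prop:normal}
There is $r_0$ with the following property. For every $\sigma\in\R$ there is a triangular map $\Theta_\sigma$, which is a regular diffeomorphism of $H^r$ for all $r\geq r_0-\ell$, such that the substitution $u=\Theta_\sigma(v)$ transforms \eqref{eq:general} into
\begin{equation}\label{eq:v}
\partial_tv=Y(v):=S(v)v+Z(v),
\end{equation}
where:
\begin{enumerate}[(i)]
\item $S(v)$ is complex linear, $\Re\langle S(v)w,w\rangle_{H^\sigma}=0$ for all finitely supported $w$, and $S$ is regular from $H^{r_0}$ to $\mc L(H^{k+m},H^k)$ for all $k\in\R$;
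\item for all $r\geq r_0$ the map $Z:H^r\to H^{r+4m+3}$ is $C^1$, and $Z$, $Z'$ are bounded on bounded sets.
\end{enumerate}
If $\sigma$ ranges over a bounded interval, these maps can be chosen with uniform bounds.
\end{proposition}

We fix an integer $L\geq\ell+9m+10$. An operator on sequences \emph{has order $\nu$} if it is bounded from $H^{k+\nu}$ to $H^k$ for all $k\in\R$. By Schur's test this holds for any matrix supported on $n\simeq p$ with entries $O(n^\nu(1+|n-p|)^{-2})$. To a symbol $c=\sum_jc_jD^{\nu_j}$ of order $\nu=\nu_0$ we associate
$$(T_cv)_n:=\sum_{\nu_j>\nu-L}\ \sum_{|p-n|\leq n/2}\hat c_j(n-p)\,p^{\nu_j}v_p .$$
If the coefficients of $c$ have no negative modes, then $T_c$ is lower triangular.

Only finitely many symbols will be used: $a$, $f^{\pm1}$, $\dot f$, powers of $D$, and a few products and adjoints of these. By Proposition~\ref{prop:formal}(iii) there is $r_1\geq0$, \emph{independent of $\sigma$}, such that all their retained coefficients are regular from $H^{r_1}$ to $C^{2L+2}$. We also take $r_1$ so large that (A2), with $L-m$ in place of $L$, holds with $r=r_1$. The next lemma is an elementary case of Bony's calculus \cite{Bony}.

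\begin{lemma}\label{lemma:calculus}
Let $c,\tilde c$ be among these symbols, of orders $\nu,\tilde\nu$. Uniformly for $u$ in bounded subsets of $H^{r_1}$, the operators
$$T_c,\qquad T_cT_{\tilde c}-T_{c\tilde c},\qquad T_c^*-T_{c^*}$$
have orders $\nu$, $\nu+\tilde\nu-L$ and $\nu-L$. Moreover $X'(u)-T_a$ is bounded from $H^0$ to $H^{L-m}$.
\end{lemma}

\begin{proof}
The first three matrices are supported on comparable indices, and the claim on $T_c$ is Schur's test. The $(n,q)$ entry of $T_cT_{\tilde c}$ is a sum of terms
$$\hat c_j(n-p)\,p^{\nu_j}\,\hat{\tilde c}_k(p-q)\,q^{\tilde\nu_k}.$$
If $|n-p|$ and $|p-q|$ are at most $n/10$, no cut-off is active. Taylor's formula for $p^{\nu_j}$ at $q$ then gives the corresponding terms of $T_{c\tilde c}$, with a relative error $O(n^{-L}(1+|p-q|)^L)$. In the other terms of either matrix, the decay of the Fourier coefficients gains $n^{-L}$. Schur's test concludes, and the adjoint is treated in the same way. The last claim follows from (A2), because the entries removed by the cut-off are $O(\max(n,p)^{m-2L-2})$.
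\end{proof}

For water waves the following paralinearisation is known in a sharper form, see \cite{AM,ABZ}. We deduce it from (A1) and (A2).

\begin{lemma}\label{lemma:para}
Let $r\geq r_1+L+2\ell+2$. Then $X(u)-T_au$ is bounded in $H^{r+L-m-2}$ for $u$ in bounded subsets of $H^r$.
\end{lemma}

\begin{proof}
Let $N$ be large, $M:=N^{1-1/r}$ and $w:=u-P_Mu$. Then $\|w\|_{H^0}\lesssim N^{1-r}$ and $\|w\|_{H^\ell}\lesssim N^{\ell+1-r}$. Taylor's formula gives, in $H^0$,
$$X(u)=X(P_Mu)+X'(u)w+O(N^{2(\ell+1-r)}).$$
By (A1) we have $\|\Delta_NX(P_Mu)\|_{H^0}\lesssim_kN^{-k}M^{k+\ell}$ for all $k$, so this term decays faster than any power of $N$. Also $\Delta_NT_aP_Mu=0$. By Lemma~\ref{lemma:calculus},
$$\|\Delta_N(X(u)-T_au)\|_{H^0}\lesssim\|\Delta_N(X'(u)-T_a)w\|_{H^0}+N^{2(\ell+1-r)}\lesssim N^{m-L+1-r}.$$
We sum over dyadic $N$.
\end{proof}

Next we define a lower triangular matrix $E(u)$, whose $n$-th row depends only on $P_{n-1}u$, by
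\begin{equation}\label{Def:E}
(E(u)v)_n:=(1-\theta_n)v_n+\theta_n\big(T_{f(P_{n-1}u)}v\big)_n,\qquad\theta_n:=\chi\big(\|P_{n-1}u\|_{H^{r_1}}^2/R_n\big).
\end{equation}
Here $R_n$ is the largest integer $R\in[1,n]$ such that, on the ball $\{\|u\|_{H^{r_1}}^2\leq2R\}$:
\begin{itemize}
\item the $n$-th row of $T_f$ has $\ell^1$ norm at most $n^{1/2}$;
\item the Hermitian part of its diagonal block is at least $1/n$.
\end{itemize}
If there is no such integer we put $\theta_n:=0$. On bounded sets the rows of $T_f$ are bounded, and the diagonal blocks converge uniformly to $\av(f_0)$, which is bounded below. Hence $R_n\to\infty$. When $\sigma$ ranges over a bounded interval, we impose the two conditions for all these $\sigma$ at once.

For every $u$, the $n$-th diagonal block of $E(u)$ has an inverse of norm at most $n$. Consequently the recursion
\begin{equation}\label{Def:Theta}
u=E(u)v
\end{equation}
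defines a triangular bijection $\Theta_\sigma:v\mapsto u$ of the space of all sequences.

\begin{lemma}\label{lemma:Theta}
Let $r_2:=r_1+L+2$.
\begin{enumerate}[(i)]
\item $E$ and $E^{-1}$ are regular from $H^{r_2}$ to $\mc L(H^k)$ for all $k\in\R$. The operators $E-T_f$ and $E^{-1}-T_{f^{-1}}$ have order $-L$, uniformly on bounded subsets of $H^{r_2}$.
\item With $\dot E:=E'(u)[X(u)]$, the operator $\dot E-T_{\dot f}$ has order $-L$, uniformly on bounded subsets of $H^{r_2+\ell}$.
\item $\Theta_\sigma$ is a regular diffeomorphism of $H^r$ for every $r\geq r_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a bounded subset of $H^{r_1}$ we have $\theta_n=1$ for large $n$. There the entries of $E$, and each of their derivatives in $u$, are $O((1+|n-p|)^{-2})$. So $E$ is regular from $H^{r_1}$ to $\mc L(H^k)$. The bound
$$\|w-P_{n-1}w\|_{H^{r_1}}\leq n^{-L}\|w\|_{H^{r_2}},$$
applied to $w=u$ and to $w=X(u)$, gives the claims on $E-T_f$ and $\dot E-T_{\dot f}$.

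To invert $E$ on $H^k$, note that the range of $1-P_N$ is invariant under lower triangular operators. On this range both $T_{f^{-1}}E$ and $ET_{f^{-1}}$ equal $1+O(N^{-L})$, by Lemma~\ref{lemma:calculus}. So $E$ is invertible there if $N$ is large. The finite triangular matrix $P_NEP_N$ is invertible as well. Thus $E$ is invertible on $H^k$, with uniform bounds on bounded subsets of $H^{r_2}$. The identity $E^{-1}-T_{f^{-1}}=(1-T_{f^{-1}}E)E^{-1}$ completes the proof of (i).

Let $v\in H^r$ and $u=\Theta_\sigma(v)$. By the choice of $R_n$,
$$|u_n|\leq n^{1/2}\max_{n/2\leq p\leq n}|v_p|\lesssim n^{1/2-r}\|v\|_{H^r}.$$
Hence $\|u\|_{H^{r_1}}\lesssim\|v\|_{H^r}$, and then \eqref{Def:Theta} shows that $\Theta_\sigma$ maps bounded subsets of $H^r$ to bounded subsets of $H^r$. Its inverse $u\mapsto E(u)^{-1}u$ is regular on $H^r$, with differential
$$w\longmapsto E(u)^{-1}\big(w-E'(u)[w]v\big).$$
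The operator $w\mapsto E'(u)[w]v$ is strictly lower triangular and bounded from $H^{r_1}$ to $H^r$. In particular its norm on the range of $1-P_N$ in $H^r$ is $O(N^{-1})$. The argument used for $E$ shows that the differential is invertible, uniformly on bounded sets. The inverse function theorem gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Set $r_0:=r_2+2\ell$. Differentiating \eqref{Def:Theta} in time we obtain $\partial_tv=Y(v)$ with
$$Y(v)=E^{-1}\big(X(u)-\dot Ev\big)=E^{-1}(T_aE-\dot E)v+E^{-1}\big(X(u)-T_au\big).$$
For $r\geq r_0$ this map is regular from $H^r$ to $H^{r-\ell}$. With the symbols evaluated at $u=\Theta_\sigma(v)$, we define
$$S(v):=\tfrac12\big(T_{a^\sharp}-D^{-2\sigma}T_{a^\sharp}^*D^{2\sigma}\big),\qquad Z(v):=Y(v)-S(v)v.$$
Then (i) is clear. By Lemmas~\ref{lemma:calculus} and \ref{lemma:Theta} and Proposition~\ref{prop:formal}(ii), both $E^{-1}(T_aE-\dot E)$ and $S$ equal $T_{a^\sharp}$ up to order $m-L$. Hence
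\begin{equation}\label{eq:conj}
E^{-1}(T_aE-\dot E)-S\quad\text{has order }m-L,
\end{equation}
uniformly on bounded subsets of $H^{r_0}$.

Using also Lemma~\ref{lemma:para}, and the regularity of $Z$ from $H^r$ to $H^{r-\ell}$, we have on bounded subsets of $H^r$
$$\|\Delta_NZ(v)\|_{H^0}\lesssim N^{-r-(L-m-2)},\qquad\|\Delta_NZ''(v)[w,w]\|_{H^0}\lesssim N^{-r+\ell}\|w\|_{H^r}^2 .$$
For $\|w\|_{H^r}\leq1$ and $0<\varepsilon\leq1$, Taylor's formula between $v$ and $v+\varepsilon w$ then gives
$$\|\Delta_NZ'(v)w\|_{H^0}\lesssim\varepsilon^{-1}N^{-r-(L-m-2)}+\varepsilon N^{-r+\ell}.$$
We take $\varepsilon=N^{-\ell-4m-4}$. By the choice of $L$, the right-hand side is $O(N^{-r-4m-4})$. So the series $\sum_N\Delta_NZ$ and its differential converge in $H^{r+4m+3}$, uniformly on bounded sets. This proves (ii).
\end{proof}

We end the section with the facts on the flow that we need.

\begin{proposition}\label{prop:unique}
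Let $u$ be a solution of \eqref{eq:general} on a compact interval $I\ni0$.
\begin{enumerate}[(i)]
\item It is the only solution on $I$ with datum $u(0)$.
\item Suppose that $u$ is bounded in $H^r$, $r\geq r_0$, and that $u(0)\in H^\sigma$ with $r_0\leq\sigma\leq r+1$. Then
\begin{equation}\label{eq:almost}
\Big|\,\|\Theta_\sigma^{-1}u(t)\|_{H^\sigma}-\|\Theta_\sigma^{-1}u(0)\|_{H^\sigma}\Big|\leq C,\qquad t\in I,
\end{equation}
where $C$ depends only on $r$, $I$ and the bound in $H^r$.
\item If $u(0)\in H^{s-}$, then $u\in C(I;H^r)$ for all $r<s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first note that a function $w$, bounded in $H^{r_0}$ and Lipschitz in $H^0$, vanishes if
\begin{equation}\label{eq:linear}
\|\partial_tw-T_{a(u)}w\|_{H^0}\lesssim\|w\|_{H^0},\qquad w(0)=0 .
\end{equation}
Indeed, take $E$ and $S$ associated with $\sigma=0$, and put $y:=E(u)^{-1}w$. By \eqref{eq:conj} we have $\|\partial_ty-Sy\|_{H^0}\lesssim\|y\|_{H^0}$. Since $S$ is skew-symmetric in $H^0$, Gronwall's lemma gives $y=0$.

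The difference $w$ of two solutions satisfies $\partial_tw=X'(u)w+O(\|w\|_{H^\ell}^2)$ in $H^0$. Since $\|w\|_{H^\ell}^2\leq\|w\|_{H^0}\|w\|_{H^{2\ell}}$, it satisfies \eqref{eq:linear}. This proves (i).

For (ii), let $v:=\Theta_\sigma^{-1}u$ and consider the linear finite dimensional problems
$$\partial_ty^N=P_NS(v)y^N+P_NZ(v),\qquad y^N(0)=P_Nv(0).$$
By Proposition~\ref{prop:normal} we have $\|y^N(t)\|_{H^\sigma}\leq\|v(0)\|_{H^\sigma}+C$. A subsequence converges, uniformly in time in weaker norms, to a solution of $\partial_ty=S(v)y+Z(v)$ with the same bound and with $y(0)=v(0)$. By \eqref{eq:conj} the function $w:=E(u)(y-v)$ satisfies \eqref{eq:linear}, so $y=v$. This is one half of \eqref{eq:almost}, and the other half follows by exchanging the times $0$ and $t$. Finally (iii) follows by iterating (ii) and interpolating.
\end{proof}

The solutions on $I$ form a closed subset of $C(I;H^{r_0})$, on which evaluation at any time is continuous and injective. By the Lusin--Souslin theorem, $\mc O_t$ is a Borel set and $\Phi_t:\mc O_t\to\mc O_{-t}$ is a Borel isomorphism.

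\section{Quasi-invariant measures}\label{sect:quasi}

We can now prove Theorem~\ref{TH:general}. Let
$$s\geq s_0:=r_0+3m+3,\qquad\sigma:=s+\tfrac12,\qquad r:=s-2m-1,\qquad\Theta:=\Theta_\sigma .$$
We denote by $\Psi_t:=\Theta^{-1}\Phi_t\Theta$ the flow of \eqref{eq:v}, defined on $\mc U_t:=\Theta^{-1}(\mc O_t)\cap H^{s-}$.

For a real linear operator on sequences, let $\tr_n$ be the real trace of its $n$-th diagonal block. We define
\begin{equation}\label{Def:F}
F(v):=\sum_{n\geq1}\tr_n\Big(w\mapsto S'(v)[w]v+Z'(v)w\Big)-2\Re\langle Z(v),v\rangle_{H^\sigma}.
\end{equation}
Let $F_N(v)$ be the same expression evaluated at $P_Nv$, with the sum restricted to $n\leq N$.

The law of $P_Nv$ under $\gamma_s$ has density proportional to $\exp(-\|P_Nv\|_{H^\sigma}^2)$. The divergence with respect to this law of a vector field $W$ on the range of $P_N$ is
$$\delta(W):=\operatorname{div}W-2\Re\langle W,P_Nv\rangle_{H^\sigma}.$$

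\begin{lemma}\label{lemma:div}
We have $\delta(P_NY\circ P_N)=F_N$. The functions $F$ and $F_N$ are continuous on $H^r$ and bounded on bounded sets, uniformly in $N$. If $v^N\to v$ in $H^r$, then $F_N(v^N)\to F(v)$.
\end{lemma}

\begin{proof}
We have $Y'(v)w=S(v)w+S'(v)[w]v+Z'(v)w$. The diagonal blocks of $S(v)$ are skew-Hermitian, so their real traces vanish. Moreover $\Re\langle SP_Nv,P_Nv\rangle_{H^\sigma}=0$. This gives the identity.

If $w$ is supported on the mode $n$ and $|w_n|=1$, then on bounded subsets of $H^r$
$$\big|(S'(v)[w]v)_n\big|\lesssim n^{r_0+m-r}\leq n^{-2},\qquad\big|(Z'(v)w)_n\big|\lesssim n^{-4m-3}.$$
The last term of \eqref{Def:F} is continuous on $H^r$ and bounded on bounded sets, because $2\sigma-r=r+4m+3$. The remaining claims follow by dominated convergence.
\end{proof}

We do not know whether the Galerkin approximations of \eqref{eq:v} satisfy uniform energy estimates in $H^r$. We obtain their compactness from the measure instead. Fix $R>0$ and $t>0$; negative times are treated in the same way. Let
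$$Y^N(v):=\chi\big(\|P_Nv\|_{H^r}^2/R\big)P_NY(P_Nv),\qquad\delta_N:=\delta(Y^N).$$
The flow $\Psi^N_\tau$ of $Y^N$ is global and fixes the modes $n>N$. Liouville's formula reads
\begin{equation}\label{eq:Liouville}
\int\varphi(\Psi_\tau^Nv)\exp\Big(\int_0^\tau\delta_N(\Psi^N_{\tau'}v)\,d\tau'\Big)\gamma_s(dv)=\int\varphi\,d\gamma_s
\end{equation}
for every Borel function $\varphi\geq0$. Let $\mc U_{t,R}$ be the set of $v\in\mc U_t$ such that $\|\Psi_\tau v\|_{H^r}^2<R$ for all $\tau\in[0,t]$. By Proposition~\ref{prop:unique}(iii), these sets increase to $\mc U_t$ as $R\to\infty$.

\begin{proposition}\label{prop:conv}
On $\mc U_{t,R}$, the quantity $\sup_{0\leq\tau\leq t}\|\Psi^N_\tau v-\Psi_\tau v\|_{H^r}$ tends to zero in $\gamma_s$-measure as $N\to\infty$. Moreover $\gamma_s(\mc U_\tau)\to1$ as $\tau\to0$.
\end{proposition}

\begin{proof}
We have
$$\delta_N=\chi F_N+\frac2R\,\chi'\,\Re\langle Y(P_Nv),P_Nv\rangle_{H^r},$$
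and $Y(P_Nv)$ is bounded in $H^{r-m}$ on the support of the cut-off. By Proposition~\ref{prop:normal} and Lemma~\ref{lemma:div},
\begin{equation}\label{eq:growth}
|\delta_N(v)|+\|Y^N(v)\|_{H^{r+1}}\leq C(R)\big(1+\|v\|_{H^{r+m+1}}\big).
\end{equation}
Since $r+m+1<s$, the right-hand side has all exponential moments by Fernique's theorem.

We bound the density $j_\tau$ of $(\Psi^N_\tau)_\#\gamma_s$ with respect to $\gamma_s$ by the argument of Cruzeiro \cite{Cru}. By \eqref{eq:Liouville} we have $j_\tau(\Psi^N_\tau v)=\exp(-\int_0^\tau\delta_N(\Psi^N_{\tau'}v)\,d\tau')$. The number $\Xi:=\sup_{0\leq\tau\leq t}\|j_\tau\|_{L^2(\gamma_s)}$ is finite, because $\delta_N$ is bounded for fixed $N$. By the Jensen and Cauchy--Schwarz inequalities,
$$\|j_\tau\|_{L^2(\gamma_s)}^2=\int j_\tau\circ\Psi^N_\tau\,d\gamma_s\leq\frac1t\int_0^t\!\!\int e^{t|\delta_N|}j_{\tau'}\,d\gamma_s\,d\tau'\leq\Xi\,\big\|e^{t|\delta_N|}\big\|_{L^2(\gamma_s)}.$$
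Hence $\Xi\leq C(R,t)$. Using \eqref{eq:growth} once more we get
\begin{equation}\label{eq:tight}
\sup_N\int\omega_N\,d\gamma_s<\infty,\qquad\omega_N(v):=\|v\|_{H^{r+1}}^2+\int_0^t\|\partial_\tau\Psi^N_\tau v\|_{H^{r+1}}^2\,d\tau .
\end{equation}

Fix $v$. Along any subsequence on which $\omega_N(v)$ is bounded, the curves $\tau\mapsto\Psi^N_\tau v$ are relatively compact in $C([0,t];H^r)$. Every limit point $y$ solves
$$\partial_\tau y=\chi\big(\|y\|_{H^r}^2/R\big)Y(y),\qquad y(0)=v.$$
Thus $y$ solves \eqref{eq:v} as long as $\|y\|_{H^r}^2<R$. By \eqref{eq:tight} and Fatou's lemma such a subsequence exists for almost every $v$. As $R$ is arbitrary, almost every $v$ gives rise to a local solution, which is the second claim.

If $v\in\mc U_{t,R}$, uniqueness forces $y(\tau)=\Psi_\tau v$ on the whole of $[0,t]$. So for every $K>0$
$$1_{\{\omega_N(v)\leq K\}}\sup_{0\leq\tau\leq t}\|\Psi^N_\tau v-\Psi_\tau v\|_{H^r}\longrightarrow0 .$$
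Since $\gamma_s(\omega_N>K)\lesssim1/K$ uniformly in $N$, the first claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:general}]
Put $\mc J_t(v):=\exp(\int_0^tF(\Psi_\tau v)\,d\tau)$. Along a subsequence, the convergence in Proposition~\ref{prop:conv} holds for almost every $v\in\mc U_{t,R}$. For such $v$ and large $N$, the cut-off equals one near the approximate trajectory. By Lemma~\ref{lemma:div}, the exponential in \eqref{eq:Liouville} with $\tau=t$ then tends to $\mc J_t(v)$.

We apply Fatou's lemma and let $R\to\infty$. This gives
\begin{equation}\label{eq:Fatou}
\int_{\mc U_t}\varphi(\Psi_tv)\,\mc J_t(v)\,\gamma_s(dv)\leq\int\varphi\,d\gamma_s
\end{equation}
for every bounded continuous $\varphi\geq0$ on $H^r$. Being an inequality between finite Borel measures, \eqref{eq:Fatou} extends to all Borel $\varphi\geq0$. It holds for both signs of $t$.

Let $A\subset\mc U_t$ be a Borel set. The choice $\varphi=1_{\Psi_t(A)}$ gives $\int_A\mc J_t\,d\gamma_s\leq\gamma_s(\Psi_t(A))$. Next we use \eqref{eq:Fatou} at time $-t$ with $\varphi=1_A\mc J_t$. Since $(\mc J_t\circ\Psi_{-t})\,\mc J_{-t}=1$, we obtain the opposite inequality. Hence
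$$\gamma_s(\Psi_t(A))=\int_A\mc J_t\,d\gamma_s,$$
and applying $\Theta$ we get \eqref{eq:density}. The other assertions are contained in Proposition~\ref{prop:normal}, Lemma~\ref{lemma:div} and Proposition~\ref{prop:conv}.
\end{proof}

Together with Proposition~\ref{prop:WW}, this proves Theorem~\ref{TH:WW}(i).

\section{Singular measures}\label{sect:sing}

It remains to prove Theorem~\ref{TH:WW}(ii), so we return to \eqref{WW}. We let $\sigma$ increase to $s$ in \eqref{eq:almost}. Under $\gamma_s$ the norms diverge, at a rate which depends on the surface through
$$\mc I(u):=\av\big(\rho^{-2s}h^{-1}\tr b_0\big)=\av(\lambda)^{2s}\,\av\big(\lambda^{-2s-\frac32}+\lambda^{-2s+\frac32}\big).$$

\begin{lemma}\label{lemma:I}
As $\sigma\uparrow s$, we have $2(s-\sigma)\|\Theta_\sigma^{-1}u\|_{H^\sigma}^2\to\mc I(u)$ in $\gamma_s$-probability. Moreover $\dot{\mc I}\neq0$ almost surely with respect to $\gamma_s$.
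\end{lemma}

\begin{proof}
Let $\varepsilon:=s-\sigma\in(0,1)$ and $y:=D^\sigma u^+$, so that $y_n=n^{-1/2-\varepsilon}g_n$. Here $\mathbb S$ consists of the half-integers $0,\frac12,1,\dots$. By Lemmas~\ref{lemma:calculus} and \ref{lemma:Theta}, the operator $D^\sigma E^{-1}D^{-\sigma}$ differs from multiplication by $f_0^{-1}$ by an operator bounded from $H^{-1/2}$ to $H^0$. Therefore
$$\|\Theta_\sigma^{-1}u\|_{H^\sigma}=\big(\av(y^*W_\sigma y)\big)^{1/2}+O(1),\qquad W_\sigma:=(f_0f_0^*)^{-1}=\rho^{-2\sigma}h^{-1}b_0,$$
where the error is bounded in terms of $\|u\|_{H^{s-1/2}}$. We expand
$$\av(y^*W_\sigma y)=\sum_{k\in\Z}\tr\big(\hat W_\sigma(-k)Q_k\big),\qquad Q_k:=\sum_{n,\,n+k\geq1}y_{n+k}y_n^*.$$
The mean of $Q_k$ vanishes for $k\neq0$, and the mean of $Q_0$ is $\sum_{n}n^{-1-2\varepsilon}$ times the identity. The variances are bounded uniformly in $k$ and $\varepsilon$. Since $|\hat W_\sigma(k)|\leq C(u)(1+|k|)^{-2}$, the contribution of the centred parts is bounded in probability. The first claim follows because $2\varepsilon\sum_nn^{-1-2\varepsilon}\to1$.

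The differential of $\mc I$ with respect to $\eta$ is $\zeta\mapsto\av(P'(\eta_x)\zeta_x)$, where
$$P(p):=c_1(1+p^2)^{\frac12}+c_2\big((1+p^2)^{-s-\frac34}+(1+p^2)^{-s+\frac34}\big)$$
and the numbers $c_1,c_2>0$ depend on $\eta$. As $G(\eta)$ is symmetric,
$$\dot{\mc I}=-\av\big(\psi\,G(\eta)\partial_xP'(\eta_x)\big).$$
Under $\gamma_s$ the functions $\eta$ and $\psi$ are independent. Given $\eta$, the variable $\dot{\mc I}$ is thus Gaussian, and it is degenerate only if $G(\eta)\partial_xP'(\eta_x)=0$. The kernel of $G(\eta)$ consists of the constants, so in that case $P'(\eta_x)$ is constant. But $P'$ is analytic and non-constant, and $\eta_x$ is continuous. Hence $\eta_x$ is constant and $\eta=0$, an event of probability zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:WW}(ii)]
We consider $t>0$, the other case being identical. By the Lebesgue decomposition there is a Borel set $A_t\subset\mc O_t$ such that $(\Phi_t)_\#(\gamma_s|_{A_t})$ is the absolutely continuous part of $(\Phi_t)_\#(\gamma_s|_{\mc O_t})$. We have to show that $\gamma_s(A_t)>0$ for at most countably many $t$.

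On $A_t$, Lemma~\ref{lemma:I} applies both to $u$ and to $\Phi_tu$. We use \eqref{eq:almost} with $r=s-1$, multiply it by $\sqrt{2(s-\sigma)}$ and let $\sigma\uparrow s$. It follows that, for almost every $u\in A_t$,
$$\mc I(\Phi_tu)=\mc I(u),\qquad\dot{\mc I}(\Phi_tu)\neq0 .$$
So the $C^1$ function $\tau\mapsto\mc I(\Phi_\tau u)-\mc I(u)$ on $[0,t]$ has a simple zero at $t$.

For $j\in\N$, let $A_{t,j}$ be the set of $u\in\mc O_t$ for which this function vanishes at $t$ and at no other point of $[t-1/j,t]\cap[0,t]$. Up to a null set, $A_t$ is contained in $\bigcup_jA_{t,j}$. For fixed $j$, the sets $A_{t,j}$ and $A_{t',j}$ are disjoint whenever $0<t-t'\leq1/j$. Hence only countably many of them have positive measure. Taking the union over $j$ ends the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} T. Alazard, P. Baldi, \emph{Gravity capillary standing water waves}, Arch. Ration. Mech. Anal. 217 (2015), 741--830.

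\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{On the water-wave equations with surface tension}, Duke Math. J. 158 (2011), 413--499.

\bibitem{AM} T. Alazard, G. M\'etivier, \emph{Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves}, Comm. Partial Differential Equations 34 (2009), 1632--1704.

\bibitem{AmM} D. Ambrose, N. Masmoudi, \emph{The zero surface tension limit of two-dimensional water waves}, Comm. Pure Appl. Math. 58 (2005), 1287--1315.

\bibitem{BG} N. Barashkov, M. Gubinelli, \emph{The $\Phi^4_3$ measure via Girsanov's theorem}, Electron. J. Probab. 26 (2021).

\bibitem{BD} M. Berti, J.-M. Delort, \emph{Almost global solutions of capillary-gravity water waves equations on the circle}, Springer, 2018.

\bibitem{BGMS} M. Berti, R. Grande, A. Maspero, G. Staffilani, \emph{Rogue waves and large deviations for 2D pure gravity deep water waves}, preprint, 2025.

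\bibitem{Bony} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 209--246.

\bibitem{Coe} J. Coe, \emph{Singular evolution of Gaussian measures under energy-critical and supercritical nonlinear Schr\"odinger equations}, arXiv:2611.03065.

\bibitem{CT} J. Coe, L. Tolomeo, \emph{Sharp quasi-invariance threshold for the cubic Szeg\H o equation}, arXiv:2404.14950.

\bibitem{Cru} A. B. Cruzeiro, \emph{\'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires}, J. Funct. Anal. 54 (1983), 206--227.

\bibitem{DT} A. Debussche, Y. Tsutsumi, \emph{Quasi-invariance of Gaussian measures transported by the cubic NLS with third-order dispersion on $\mathbf T$}, arXiv:2002.04899.

\bibitem{DIP} Y. Deng, A. Ionescu, F. Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, II: propagation of randomness}, preprint, 2025.

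\bibitem{For} J. Forlano, \emph{Improved quasi-invariance result for the periodic Benjamin-Ono-BBM equation}, arXiv:2501.17180.

\bibitem{GLT0} G. Genovese, R. Luc\`a, N. Tzvetkov, \emph{Transport of Gaussian measures with exponential cut-off for Hamiltonian PDEs}, J. Anal. Math. 150 (2023).

\bibitem{GLT} G. Genovese, R. Luc\`a, N. Tzvetkov, \emph{Quasi-invariance of Gaussian measures for the periodic Benjamin-Ono-BBM equation}, arXiv:2107.03445.

\bibitem{IPT} G. Iooss, P. Plotnikov, J. Toland, \emph{Standing waves on an infinitely deep perfect fluid under gravity}, Arch. Ration. Mech. Anal. 177 (2005), 367--478.

\bibitem{Lan} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005), 605--654.

\bibitem{OST} T. Oh, P. Sosoe, N. Tzvetkov, \emph{An optimal regularity result on the quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation}, J. \'Ec. polytech. Math. 5 (2018), 793--841.

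\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{Modified energies for the periodic generalized KdV equation and applications}, arXiv:2107.01926.

\bibitem{Ramer} R. Ramer, \emph{On nonlinear transformations of Gaussian measures}, J. Funct. Anal. 15 (1974), 166--187.

\bibitem{dSL} A.-S. de Suzzoni, M. Latocca, \emph{Obstruction to quasi-invariance of Gaussian measures under transport flows on Riemannian manifolds}, arXiv:2609.01105.

\bibitem{sigma} N. Tzvetkov, \emph{Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015), e28.

\bibitem{TzBO} N. Tzvetkov, \emph{New non degenerate invariant measures for the Benjamin-Ono equation}, arXiv:2304.10165.

\end{thebibliography}

\end{document}
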